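# Are the maximum cut and the minimum bisection of a random regular graph complementary?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many equations must fail in a system $x_i+x_j=b_{i,j}\pmod 2$ indexed by the edges of a sparse random graph. For $b\equiv1$ this is the number of edges missed by a maximum cut. For fair random $b$ it is the ground state of the $\pm J$ spin glass. For $b\equiv0$, with $x$ required to be balanced, it is the minimum bisection. Zdeborová and Boettcher conjectured that on the random $d$-regular graph the three numbers agree up to $o(n)$. We prove that the first two agree for $d=3$, for every even $d$, and for the Erdős–Rényi graph of every fixed average degree. We also prove that the third is smaller by a positive multiple of $n$ for every even $d\ge12000$. Thus the conjecture is false.

## 1. Introduction

Let $G$ be a graph on $[n]$ with $e(G)$ edges, and consider the system
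$$x_i+x_j=b_{i,j}\pmod 2,\qquad (i,j)\in E(G),\tag{1.1}$$
in Boolean variables $x_1,\dots,x_n$. Given $G$, the $b_e$ are independent, with $\Pr(b_e=1)=\hat p$. Let $F_n(\hat p)$ be the least number of equations violated by an assignment.

Three cases stand out.

- If $\hat p=1/2$, then $F_n$ is the optimum of random MAX-2-XORSAT, or the ground state of the $\pm J$ spin glass on $G$.
- If $\hat p=1$, then $F_n=e(G)-\operatorname{mc}(G)$, where $\operatorname{mc}(G)$ is the size of a maximum cut.
- If $\hat p=0$ and the numbers of zeros and ones among the $x_i$ must differ by at most one, the optimum is the minimum bisection $\operatorname{bis}(G)$.

Our graph will be $G(n,m)$, $G(n,p)$, or the uniformly random $d$-regular graph $G_{n,d}$.

Pittel and Yeum [14] compared the first two cases in the critical window of $G(n,m)$ and $G(n,p)$. Both systems are solvable there with probability of order $n^{-1/12}$, and the ratio of the two probabilities tends to $2^{-1/4}e^{1/8}$. See also Daudé and Ravelomanana [6]. Past the window the systems are rarely solvable, and the natural quantity is $F_n$; see Coppersmith et al. [5]. Bayati, Gamarnik and Tetali [1] proved that $F_n(1)/n$ converges at every fixed average degree. Do the two systems remain alike?

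For regular graphs Zdeborová and Boettcher [18] predicted more. From the cavity method and simulations they concluded that, with high probability (whp),
$$\operatorname{bis}(G_{n,d})+\operatorname{mc}(G_{n,d})=\frac{dn}2+o(n),\tag{1.2}$$
because both $\operatorname{bis}$ and $dn/2-\operatorname{mc}$ should equal $F_n(1/2)+o(n)$. Dembo, Montanari and Sen [7] confirmed (1.2) up to an error $o(\sqrt d)\,n$, as $d\to\infty$. For bounds at fixed $d$ see Coja-Oghlan et al. [3].

We show that the predicted identity for the maximum cut holds in a wide range, while the one for the bisection fails.

**Theorem 1.1.** **(i)** *For every $\gamma>0$ there is a constant $f(\gamma)$ such that, for both $G(n,m=\lfloor\gamma n/2\rfloor)$ and $G(n,p=\gamma/n)$,*
$$F_n(\hat p)/n\to f(\gamma)\quad\text{in probability, for every }\hat p\in[1/2,1].$$

**(ii)** *For $G_{n,d}$, $d\ge3$, the ratio $F_n(1/2)/n$ converges in probability to a constant $f_d$. If $d=3$ or $d$ is even, then $F_n(\hat p)/n\to f_d$ in probability for every $\hat p\in[1/2,1]$. In particular, $\operatorname{mc}(G_{n,d})/n\to d/2-f_d$.*

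**Theorem 1.2.** *Let $d\ge12000$ be even. Then whp*
$$\operatorname{bis}(G_{n,d})\le\bigl(f_d-21^{-d}\bigr)n,\qquad \operatorname{bis}(G_{n,d})+\operatorname{mc}(G_{n,d})\le\Bigl(\frac d2-21^{-d}\Bigr)n.$$
*Hence (1.2) is false.*

**Notes.** 1. Here is why (1.2) fails. A vertex with exactly half of its edges in a cut can change sides at no cost, and the spin glass has near-optimal assignments with linearly many such *free* vertices. On the other hand, cuts with imbalance at most $\delta n$ beat the spin glass by an amount of order $\delta^2n$, however small $\delta$ is. We show that both features occur in a single cut. Its free vertices then remove the imbalance, and the gain survives.

2. Our basic tool, Lemma 2.1.1, is a version of the interpolation method of Guerra and Toninelli [10] and Franz and Leone [8], in the combinatorial form of [1]. Salez [16] developed that form for prescribed degrees, and Huang [11] used it under a balance constraint. The inequalities $\operatorname{bis}\le F_n(1/2)\le F_n(1)$, up to $o(n)$, are routine consequences of the method.

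To go further we use two devices. First, we cut *vertices* into halves and interpolate over the ways of rejoining them. This is in the spirit of reflection positivity, cf. Freedman, Lovász and Schrijver [9]. Second, we bound a system by a smaller copy of itself together with a spin glass. We need no variational formula for the limits, such as the Mézard–Parisi formula (see Panchenko [13]).

3. For $G(n,p)$ the analogue of (1.2) fails for a simple reason. If $1<\gamma<2\ln2$, the giant component has fewer than $n/2$ vertices, so the minimum bisection is $o(n)$; see Luczak and McDiarmid [12]. The regular graph has no small components that could serve for balancing.

4. Splitting a vertex requires an even degree, and the case $d=3$ of Theorem 1.1 rests on a special identity. We do not settle Theorem 1.1(ii) for odd $d\ge5$, or (1.2) for odd $d$ and for even $d<12000$. We also do not prove that $\operatorname{bis}(G_{n,d})/n$ converges. The constants in Theorem 1.2 are not optimized.

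Section 2 contains the comparison inequalities. In Section 2.1 we prove a general lemma, which we apply to edges in Section 2.2 and to half-vertices in Section 2.3. Theorem 1.1 is proved in Section 3 and Theorem 1.2 in Section 4. A polynomial inequality is left to the Appendix.

## 2. Comparing the random systems

We use spins $\sigma_v=(-1)^{x_v}$ and signs $J_e=(-1)^{b_e}$. An equation of (1.1) becomes $\sigma_i\sigma_j=J_e$, and the *bias* $s:=\mathbf E J_e$ equals $1-2\hat p$.

We replace $G_{n,d}$ by the configuration model, that is, a uniform perfect matching of $dn$ half-edges. If $dn$ is odd, one half-edge stays unmatched. We replace $G(n,m)$ by $m$ edges with independent uniform ends. Both multigraphs are simple with probability bounded away from zero, and conditioning on simplicity gives the original models; see Wormald [17].

Every optimum considered below changes by $O(1)$ when one sign is changed, one edge is moved, or two edges are switched. By Azuma's inequality, a deviation of $\epsilon n$ from its mean has exponentially small probability. So it suffices to study means in the multigraph models. The case of $G(n,p)$ follows by conditioning on the number of edges.

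### 2.1. Random links between ports

Let $\Omega$ be a finite set and let $H_0:\Omega\to\mathbb R$ be arbitrary. Let $U$ be a finite set of *ports*, each port $i$ carrying a function $\tau_i:\Omega\to\{\pm1\}$. A *linking* $L$ is a set of disjoint pairs of ports, called links, each with a sign $J$. For a fixed $K>0$ put
$$\Phi(L)=\min_\Omega\Bigl[H_0+K\sum_{(i,j,J)\in L}\mathbf 1\{\tau_i\tau_j\ne J\}\Bigr].$$

Suppose the ports form classes $U_1,\dots,U_r$, with $|U_a|=np_a+O(n^{1/2})$ and $p_a>0$. A *profile* is a pair $(P^+,P^-)$ of symmetric $r\times r$ matrices with nonnegative entries, such that $\sum_b(P^+_{ab}+P^-_{ab})=p_a$. We write
$$P=P^++P^-,\qquad D=P^--P^+.$$
A random linking *follows* the profile if two conditions hold.

- Its law is invariant under permutations of the ports within each class.
- For all $a,b,J$, the number of ports of $U_a$ linked with sign $J$ to ports of $U_b$ differs from $nP^J_{ab}$ by $O(n^{1/2})$ in mean.

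**Lemma 2.1.1.** *Let $L$ and $\tilde L$ follow profiles such that $\tilde P-P$ and $\tilde D-D$ are positive semidefinite. Then*
$$\mathbf E\,\Phi(L)\le\mathbf E\,\Phi(\tilde L)+O(n^{2/3}).$$
*The error is uniform in $\Omega$, $H_0$ and the $\tau_i$, and in $(p_a)$ ranging over a compact subset of $(0,\infty)^r$.*

**Proof of Lemma 2.1.1.** The *kind* of a link is its sign together with the classes of its ports. Let $\bar\Phi(\boldsymbol\ell)$ be the average of $\Phi$ over the linkings whose numbers of links of each kind form the vector $\boldsymbol\ell$. Given this vector, $L$ and $\tilde L$ are uniform.

Adding a link of a given kind at uniformly chosen unused ports keeps a linking uniform, and changes $\Phi$ by at most $K$. So $\bar\Phi$ is $K$-Lipschitz in the $\ell_1$ norm. Extend it to all vectors with the same constant.

Put $p=\sum_ap_a$ and $N=\lfloor p(n-n^{2/3})/2\rfloor$. Draw $N$ independent triples $(a,b,J)$, the first $q$ with probabilities $\tilde P^J_{ab}/p$ and the others with probabilities $P^J_{ab}/p$. Let $\Phi_q$ be the mean of $\bar\Phi$ at the resulting vector. Then
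$$\Phi_0=\mathbf E\,\Phi(L)+O(n^{2/3}),\qquad\Phi_N=\mathbf E\,\Phi(\tilde L)+O(n^{2/3}).$$
It remains to show that $\Phi_{q+1}-\Phi_q\ge-O(n^{-2/3})$.

Expose all draws except number $q+1$. Under either profile a draw uses on average $2p_a/p$ ports of class $a$. By Hoeffding's inequality, for some $c>0$, at least $cn^{2/3}$ ports of every class remain unused with probability $1-O(e^{-cn^{1/3}})$. On this event choose a uniform linking with the exposed kinds.

Let $\Omega_x$ be the set of states whose total cost, for this linking, is within $x$ of the minimum. One more link $(i,j,J)$ raises the minimum by
$$\Delta^J(i,j)=\int_0^K\mathbf 1\{\tau_i\tau_j\equiv-J\text{ on }\Omega_x\}\,dx.\tag{2.1.1}$$
For each $x$, call two ports equivalent if their functions on $\Omega_x$ agree up to a common sign. Choose a representative and an orthonormal basis vector for each equivalence class. Assign to port $i$ the vector $v_i$ equal to plus or minus that basis vector, according to its sign relative to the representative. The integrands of $\Delta^--\Delta^+$ and $\Delta^-+\Delta^+$ are then $\langle v_i,v_j\rangle$ and $\langle v_i,v_j\rangle^2$. Hence both kernels are positive semidefinite.

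Let $\bar\Delta^J_{ab}$ be the average of $\Delta^J(i,j)$ over independent uniform unused ports $i\in U_a$ and $j\in U_b$. Requiring $i\ne j$ changes this average by $O(n^{-2/3})$. Up to that error, the conditional contribution to $\Phi_{q+1}-\Phi_q$ is
$$\frac1{2p}\operatorname{tr}\bigl[(\tilde P-P)(\bar\Delta^-+\bar\Delta^+)\bigr]+\frac1{2p}\operatorname{tr}\bigl[(\tilde D-D)(\bar\Delta^--\bar\Delta^+)\bigr].$$
Both terms are nonnegative. ∎

**Note.** The function $H_0$ may include global penalties. The only requirement is that it does not depend on the links being compared.

### 2.2. Operations on the edges

Fix $d\ge3$. A *type* is a pair $a=(w,\varepsilon)$, with a weight $w\in\mathbb Z$ and signs $\varepsilon\in\{\pm1\}^d$. All laws on types will have finite support.

Given a law $\mu$ and $s\in[-1,1]$, give the vertices of the configuration model independent types with law $\mu$. Each half-edge $h$ thereby receives a sign $\varepsilon_h$. An edge $e=\{h,h'\}$ joining $v$ and $v'$ carries the equation
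$$\sigma_v\sigma_{v'}=\varepsilon_h\varepsilon_{h'}J_e,$$
where the $J_e$ are independent signs of mean $s$. Let $H(\sigma)$ count the violated equations, and let $M(\sigma)=\sum_vw_v\sigma_v$. Define
$$\begin{aligned}C_n(\mu,s,\delta,\Lambda)&=\mathbf E\min_\sigma\bigl[H(\sigma)+\Lambda(|M(\sigma)|-\delta n)^+\bigr],\\ c(\mu,s,\delta)&=\sup_{\Lambda>0}\ \limsup_{n\to\infty}\ n^{-1}C_n(\mu,s,\delta,\Lambda).\end{aligned}\tag{2.2.1}$$
If all weights vanish, we write $c(\mu,s)$.

For fixed $\Lambda$, changing one type changes the minimum by $O(1)$. So we may prescribe the number of vertices of type $a$ to be $n\mu(a)+O(1)$, at a cost $O(n^{1/2})$. Also, $C_n/n$ is Lipschitz in $\mu$ on any fixed finite set of types.

For $|z|=1$ and real $t$, introduce
$$\chi_a(z,t)=z^w\prod_h(1+i\varepsilon_ht),\qquad\hat\mu(z,t)=\sum_a\mu(a)\operatorname{Re}\chi_a(z,t).$$
Permuting the signs of a type does not affect $C_n$. Neither does replacing $(w,\varepsilon)$ by its *mirror image* $(-w,-\varepsilon)$, since this amounts to reversing a spin. The functions $\operatorname{Re}\chi_a$ for types that are inequivalent under these operations are linearly independent. Therefore $C_n$ depends on $\mu$ only through $\hat\mu$.

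We need three laws with zero weights:

| law | signs | transform |
|---|---|---|
| $\mu_+$ | all equal to $+1$ | $\operatorname{Re}(1+it)^d$ |
| $\mu_0$ | independent and uniform | $1$ |
| $\mu_b$ (for $d=2k$) | $k$ of each sign | $(1+t^2)^k$ |

The system (1.1) corresponds to $\mu_+$. For $0\le\theta\le1$, let $T_\theta\mu$ be obtained from $\mu$ by multiplying each $\varepsilon_h$ by an independent sign of mean $\theta$. Its transform is $\hat\mu(z,\theta t)$.

**Lemma 2.2.1.**

**(a)** *If $s\ge\tilde s$, then $C_n(\mu,s,\delta,\Lambda)\le C_n(\mu,\tilde s,\delta,\Lambda)+O(n^{2/3})$.*

**(b)** *$c(\mu,\theta^2s,\delta)=c(T_\theta\mu,s,\delta)$.*

**(c)** *The limit $f_d=\lim n^{-1}\mathbf EF_n(1/2)$ exists.*

**(d)** *For $0<\alpha<1$,*
$$c\bigl(\alpha\mu+(1-\alpha)\mu_0,\,s,\,\delta\bigr)\le\alpha\,c(\mu,\alpha s,\delta/\alpha)+(1-\alpha)f_d.$$

**Proof of Lemma 2.2.1.** Throughout, the ports are the half-edges, the links are the edges, and $K=1$.

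**(a)** Condition on the types and put $\tau_h=\varepsilon_h\sigma_v$. Use one class, with $P=\tilde P=d$, $D=-sd$ and $\tilde D=-\tilde sd$.

**(b)** The product of $J_e$ and the two new signs on $e$ has mean $\theta^2s$. These products are independent.

**(c)** Divide the vertices into sets of sizes $n_1$ and $n_2$, with $1/2\le n_1/n_2\le2$, and let $\pi=(n_1,n_2)^{\mathsf T}/n$. The uniform matching follows $P=d\pi\pi^{\mathsf T}$. Separate matchings of the two sets follow $\tilde P=d\operatorname{diag}(\pi)$. Here $D=\tilde D=0$, and $\tilde P-P$ is positive semidefinite. Thus $a_n=\mathbf EF_n(1/2)$ satisfies
$$a_{n_1+n_2}\le a_{n_1}+a_{n_2}+O\bigl((n_1+n_2)^{2/3}\bigr).$$
By de Bruijn and Erdős [2], this inequality in the stated range of $n_1/n_2$ implies that $a_n/n$ converges.

**(d)** Let $A$ consist of $\lfloor\alpha n\rfloor$ vertices with law $\mu$, and let $B$ consist of the remaining vertices, with law $\mu_0$. Condition on the types in $A$ only. Put $\tau_h=\varepsilon_h\sigma_v$ in $A$ and $\tau_h=\sigma_v$ in $B$. Every link touching $B$ then has an independent uniform sign. With $\pi=(\alpha,1-\alpha)^{\mathsf T}$, the profile is
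$$P=d\pi\pi^{\mathsf T},\qquad D=-d\operatorname{diag}(\alpha^2s,0).\tag{2.2.2}$$
Compare it with $\tilde P=d\operatorname{diag}(\pi)$ and $\tilde D=D$. This profile is followed by separate matchings of $A$ and $B$, with biases $\alpha s$ and $0$. Since $B$ has no weights, the minimum splits into the two required terms. ∎

### 2.3. Operations on the vertices

Let $d=2k$. Call a function of $(z,t)$ a *sum of squares* if it equals a finite sum $\sum_j|G_j|^2$, where each $G_j$ is a complex polynomial in $z,z^{-1},t$ of degree at most $k$ in $t$.

**Lemma 2.3.1.** *If $\hat\mu'-\hat\mu$ is a sum of squares, where $\hat\mu'$ is the transform of a law $\mu'$, then $c(\mu,s,\delta)\le c(\mu',s,\delta)$.*

**Proof of Lemma 2.3.1.** Fix $\Lambda$. A *half-type* is a pair $(w,\varepsilon)$ with $\varepsilon\in\{\pm1\}^k$, and its function $\chi$ is defined as before. These functions span the polynomials allowed for $G_j$. Hence, for a finite set $\mathcal A$ of half-types,
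$$\hat\mu'-\hat\mu=\sum_{a,b\in\mathcal A}Q_{ab}\chi_a\bar\chi_b,\tag{2.3.1}$$
with $Q$ Hermitian and positive semidefinite.

The substitution $(z,t)\mapsto(\bar z,-t)$ preserves the left side and conjugates every $\chi_a$. So we may replace $Q$ by its real part. At $(z,t)=(1,0)$ the left side vanishes and every $\chi_a$ equals $1$. By semidefiniteness, $Q$ has zero row sums.

Let $a*b$ be the type obtained by adding the weights and concatenating the signs of $a$ and of the mirror image of $b$. Then $\chi_{a*b}=\chi_a\bar\chi_b$. For a matrix $N$, let $\langle N\rangle$ be the measure that puts mass $N_{ab}$ on $a*b$.

Suppose that $N$ and $\tilde N$ are symmetric with positive entries, and that $\tilde N-N$ is positive semidefinite with zero row sums. Let $\lambda$ be a nonnegative measure such that $\lambda+\langle N\rangle$ has total mass one. We claim that
$$C_n(\lambda+\langle N\rangle,s,\delta,\Lambda)\le C_n(\lambda+\langle\tilde N\rangle,s,\delta,\Lambda)+O(n^{2/3}).\tag{2.3.2}$$

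Up to rounding, take $n\lambda(a)$ whole vertices of each type $a$, and $2n\sum_bN_{ab}$ half-vertices of each half-type $a$. Give each of them its own spin. Match all their half-edges uniformly, draw the $J_e$, and condition on the outcome. Let $H_0$ be the expression minimized in (2.2.1), with $M$ summed over whole vertices and half-vertices.

The ports are now the half-vertices, classified by half-type, and $\tau_i$ is the spin of $i$. Apply Lemma 2.1.1 with
$$P^+=\tilde P^+=0,\qquad P^-=2N,\qquad\tilde P^-=2\tilde N,\qquad K=k+2\Lambda\max_{\mathcal A}|w|.$$
Reversing the spin of a half-vertex changes $H_0$ by at most $K$. So some minimizer satisfies every link. A satisfied negative link fuses half-vertices of half-types $a$ and $b$ into a vertex of type $a*b$. The matching of half-edges is independent of the links, so the fused systems are those in (2.3.2). This proves the claim.

Let $N_0$ have all entries $|\mathcal A|^{-2}$. For $0<\epsilon<1$ and $0\le x\le1$, put
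$$\lambda_x=(1-\epsilon)\bigl((1-x)\mu+x\mu'\bigr),\qquad N=\epsilon N_0,\qquad\tilde N=N+(1-\epsilon)Q/r.$$
Choose the integer $r$ so large that $\tilde N$ has positive entries. By (2.3.1), the laws $\lambda_x+\langle\tilde N\rangle$ and $\lambda_{x+1/r}+\langle N\rangle$ have the same transform. Apply (2.3.2) for $x=0,1/r,\dots,1-1/r$. Then let $n\to\infty$ and $\epsilon\to0$, in this order. ∎

**Lemma 2.3.2.** *Let $R(t)$ and $E(t)$ be polynomials of degree at most $2k$, with $R$ real and $|E(t)|\le R(t)$ for all real $t$. Then $R-\operatorname{Re}(zE)$ and $R-\operatorname{Re}E$ are sums of squares.*

**Proof of Lemma 2.3.2.** We use the matrix Fejér–Riesz theorem [15]. It states that a Hermitian matrix polynomial of degree at most $2k$, positive semidefinite on the real line, equals $V(t)^*V(t)$ for a matrix polynomial $V$ of degree at most $k$. Apply it to
$$\begin{pmatrix}R&-E\\-\bar E&R\end{pmatrix}.$$
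Evaluating the quadratic form at $(1,z)^{\mathsf T}$ gives
$$2R-2\operatorname{Re}(zE)=\sum_j|V_{j1}+zV_{j2}|^2.$$
For the second function set $z=1$. ∎

Since $|\prod_h(1+i\varepsilon_ht)|=(1+t^2)^k$, we obtain the following.

**Corollary 2.3.3.** *If the weights of $\mu$ are all $0$ or all $1$, then $\hat\mu_b-\hat\mu$ is a sum of squares.*

## 3. Maximum cut: $\hat p\ge1/2$

### 3.1. The graphs $G(n,m)$ and $G(n,p)$

Given the degrees, the half-edges of the multigraph are matched uniformly. So the proof of Lemma 2.2.1(a) gives
$$\mathbf EF_n(\hat p)\ge\mathbf EF_n(1/2)-O(n^{2/3}),\qquad\hat p\ge1/2.\tag{3.1.1}$$

For the opposite inequality take $2n$ half-vertices. Place $m$ edges with independent uniform ends among them, with signs of mean $1-2\hat p$. Condition on this system, and let $H_0$ count its violated equations.

The ports are the half-vertices, in one class. Let $L$ and $\tilde L$ be uniform perfect matchings of the ports, with all signs positive and all signs negative respectively. Then $P=\tilde P=2$, $D=-2$ and $\tilde D=2$. By Lemma 2.1.1, for every fixed $K$,
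$$\mathbf E\,\Phi(L)\le\mathbf E\,\Phi(\tilde L)+O(n^{2/3}).$$

A violated link can be repaired by reversing one of its half-vertices. Hence requiring all links to hold raises the minimum by at most $\sum_i(\deg i-K)^+$.

Enforcing $L$ produces the original system on $n$ vertices. Enforcing $\tilde L$ produces a multigraph with the same law, but each end of an edge acquires a sign recording the half in which it lies. These signs are independent, uniform, and independent of the multigraph. So the second system has $\hat p=1/2$. Therefore
$$\mathbf EF_n(\hat p)\le\mathbf EF_n(1/2)+O(n^{2/3})+2n\,\mathbf E\bigl(\operatorname{Bin}(2m,1/(2n))-K\bigr)^+.$$
Divide by $n$, let $n\to\infty$, and then let $K\to\infty$. Together with (3.1.1), this gives
$$\mathbf EF_n(\hat p)=\mathbf EF_n(1/2)+o(n).$$
Since $\mathbf EF_n(1)/n$ converges by [1], Theorem 1.1(i) follows. ∎

### 3.2. The graph $G_{n,d}$

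By Lemma 2.2.1(a) and (c), it suffices to show that $c(\mu_+,s)\le f_d$ for $-1\le s\le0$. This function is Lipschitz in $s$, so we may take $s=-\alpha$ with $0<\alpha<1$.

Put $\mu=\mu_+$ if $d=3$, and $\mu=\mu_b$ if $d=2k$. We claim that
$$c(T_{\sqrt\alpha}\,\mu,-1)\le c\bigl(\alpha\mu+(1-\alpha)\mu_0,-1\bigr).\tag{3.2.1}$$
For $d=3$ the two laws have the same transform, because
$$\operatorname{Re}(1+i\sqrt\alpha\,t)^3=1-3\alpha t^2=\alpha(1-3t^2)+1-\alpha.$$
For $d=2k$, convexity gives $(1+\alpha t^2)^k\le\alpha(1+t^2)^k+1-\alpha$, and Lemmas 2.3.1 and 2.3.2 apply.

Combining (3.2.1) with Lemma 2.2.1(b) and (d), we get
$$c(\mu,-\alpha)\le\alpha\,c(\mu,-\alpha)+(1-\alpha)f_d.$$
So $c(\mu,-\alpha)\le f_d$. This settles $d=3$. For even $d$, Corollary 2.3.3 and Lemma 2.3.1 give $c(\mu_+,-\alpha)\le c(\mu_b,-\alpha)\le f_d$. The proof of Theorem 1.1 is complete. ∎

## 4. Minimum bisection: $G_{n,d}$ and $\hat p=0$

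From now on $d=2k\ge12000$. With fair signs, a fixed assignment violates $\operatorname{Bin}(dn/2,1/2)$ equations. Hoeffding's inequality and a union bound over the $2^n$ assignments give
$$f_d\ge\frac d4-\frac12\sqrt{d\ln2}\ \ge\ \frac d4-\frac d{256}+1\ >\ \frac d5.\tag{4.1}$$

### 4.1. Nearly balanced assignments

Let $\mu_1$ be the law with weight $1$ and independent signs of mean $1/2$. Put $\nu=(\mu_1+\mu_b)/2$, so that
$$\hat\nu(z,t)=\tfrac12\operatorname{Re}\bigl[z(1+it/2)^{2k}\bigr]+\tfrac12(1+t^2)^k.$$
This law is chosen for the following scaling property, proved in the Appendix.

**Lemma 4.1.1.** *The function $\frac14\hat\nu(z^2,t)+\frac34-\hat\nu(z,t/2)$ is a sum of squares.*

In words, we may replace $T_{1/2}\nu$ by a law in which a quarter of the vertices have law $\nu$ with doubled weights, and the others have law $\mu_0$. The number of relevant vertices is divided by four, while the total weight is divided by two.

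**Proposition 4.1.2.** *For $0<\delta\le1$, we have $c(\nu,1/4,\delta)\le f_d-\delta^2/4$.*

**Proof of Proposition 4.1.2.** Let $\nu^{(2)}$ be $\nu$ with its weights doubled. Its transform is $\hat\nu(z^2,t)$. By Lemmas 2.2.1, 2.3.1 and 4.1.1, for every $\delta>0$,
$$\begin{aligned}c(\nu,\tfrac14,\delta)&=c(T_{1/2}\nu,1,\delta)\\&\le c\bigl(\tfrac14\nu^{(2)}+\tfrac34\mu_0,1,\delta\bigr)\\&\le\tfrac14\,c(\nu^{(2)},\tfrac14,4\delta)+\tfrac34f_d\\&=\tfrac14\,c(\nu,\tfrac14,2\delta)+\tfrac34f_d.\end{aligned}\tag{4.1.1}$$
The last step uses the supremum over $\Lambda$ in (2.2.1).

If $\delta\ge1$, the penalty vanishes, and we test $\sigma\equiv1$. A random half-edge has mean sign $1/4$. So an equation fails with probability $\frac12(1-\frac1{64})+o(1)$. By (4.1),
$$c(\nu,\tfrac14,\delta)\le\frac d4-\frac d{256}\le f_d-1,\qquad\delta\ge1.$$
For $\delta\le1$, let $j$ be the least nonnegative integer with $2^j\delta\ge1$. Iterating (4.1.1) $j$ times gives
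$$c(\nu,\tfrac14,\delta)\le f_d-4^{-j}\le f_d-\delta^2/4.\qquad∎$$

### 4.2. Free vertices

To use Lemma 2.1.1 we must record free vertices in a way that does not refer to the matching. In a *relaxed assignment* each vertex is in one of two conditions.

- It has a spin $\sigma_v$, and all its half-edges have the value $\tau_h=\sigma_v$.
- It is *free*, and its half-edges have values $\tau_h=\pm1$ with sum zero.

Let $S$ be the number of free vertices, and let $M$ be the sum of the spins of the other vertices. For edge signs $J_e$, define
$$H=kS+\#\{e=\{h,h'\}:\tau_h\tau_{h'}\ne J_e\}.$$
Giving a free vertex either spin changes exactly $k$ of the values $\tau_h$. Consequently:

$(*)$ *whatever spins are given to the free vertices, the resulting assignment violates at most $H$ equations.*

**Lemma 4.2.1.** *Let $\phi=5^{-k-2}$. With fair signs, the minimum over relaxed assignments satisfies*
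$$\mathbf E\min\bigl[H+d|M|+d(\phi n-S)^+\bigr]\le f_dn+o(n).$$

**Proof of Lemma 4.2.1.** Fix $0<\lambda<1$. Let $\Gamma_j$ be the minimum of $H-\lambda S$ when only the vertices $1,\dots,j$ may be free. Then $\Gamma_0=F_n(1/2)$ and $\Gamma_{j+1}\le\Gamma_j$. We show that, uniformly for $j<n/5$,
$$\mathbf E\,\Gamma_{j+1}\le\mathbf E\,\Gamma_j-\lambda\bigl(5^{-k}-o(1)\bigr).\tag{4.2.1}$$

The vertex $v=j+1$ has no loops with probability $1-O(1/n)$. Conditionally on this, the system can be generated by the usual pinching operation, cf. [4]:

1. Generate the system on the other $n-1$ vertices.
2. Choose a uniform sequence of $k$ distinct oriented edges.
3. Replace each by a path of length two through $v$, using the half-edges of $v$ in order.
4. Choose the two new signs uniformly, subject to their product being the old sign.

Let $\Gamma_j^{\rm old}$ be the minimum in the system on $n-1$ vertices. If $v$ has a spin, a violated old edge forces a violated edge in its replacing path. Hence $\Gamma_j\ge\Gamma_j^{\rm old}$.

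Fix a minimizer for $\Gamma_j^{\rm old}$ before choosing the $k$ edges. By $(*)$ and (4.1), whp it has $H\ge dn/5$. Since $kS\le dn/10$, it violates at least a fifth of the edges. So with probability at least $5^{-k}-o(1)$ all $k$ chosen edges are violated.

On this event, choose the values at $v$ to satisfy all $d$ new edges. The two values on each path are opposite, so $v$ is free. Its cost $k$ replaces the cost of the $k$ violated edges. Thus
$$\Gamma_{j+1}\le\Gamma_j^{\rm old}-\lambda\le\Gamma_j-\lambda,$$
which proves (4.2.1).

Summing (4.2.1) and using concentration, we find that whp
$$\Gamma_{\lfloor n/5\rfloor}\le F_n(1/2)-\lambda\phi n.$$
By $(*)$, a minimizer has $H\ge F_n(1/2)$. Hence it has $S\ge\phi n$ and $H\le F_n(1/2)+\lambda n$.

Finally, take independent uniform signs $\xi_v$. Multiply every half-edge value at $v$, and the spin of $v$ if it has one, by $\xi_v$. Multiply the sign of each edge $vv'$ by $\xi_v\xi_{v'}$. This preserves $H$, $S$ and the law of the system. Given the original system and assignment, the new $M$ is a sum of at most $n$ independent uniform signs, so $\mathbf E|M|\le n^{1/2}$. Since $\lambda$ is arbitrary, the lemma follows. ∎

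### 4.3. Proof of Theorem 1.2

For a signed configuration multigraph let
$$\Psi=\min\bigl[H+d(|M|-S)^+\bigr],$$
the minimum being over relaxed assignments.

Suppose first that all signs are $+1$. By $(*)$, we can give spins to the free vertices so that the cut has at most $H$ edges and the total spin has absolute value at most $(|M|-S)^++1$. Moving one vertex across the cut costs at most $d$. Hence
$$\operatorname{bis}\le\Psi+d.\tag{4.3.1}$$

The term $kS+d(|M|-S)^+$ does not depend on the edges. By Lemma 2.1.1, lowering the bias from $1$ to $1/4$ decreases $\mathbf E\Psi$ by at most $O(n^{2/3})$. As in Lemma 2.2.1(b), we realize bias $1/4$ by giving the vertices independent types with law $\mu_1$, and giving an edge $\{h,h'\}$ the sign $\varepsilon_h\varepsilon_{h'}$.

Let $\mu_*$ be the law with weight $1$ and independent uniform signs, and put $\eta=2^{-d-1}$. Every sign vector has $\mu_1$-probability at least $4^{-d}$, so $\mu_1\ge2\eta\mu_*$. Therefore
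$$\mu_1=\eta\mu_*+(1-\eta)\frac{\mu_1+\mu_2}2,\qquad\text{where}\quad\mu_2:=\frac{(1+\eta)\mu_1-2\eta\mu_*}{1-\eta}$$
is a probability law with all weights equal to $1$. Accordingly, divide the vertices into a set $B$ of $\eta n$ vertices with law $\mu_*$, and a set $A$ of the remaining vertices with law $(\mu_1+\mu_2)/2$. Rounding and fixing these sizes costs $O(n^{1/2})$.

Forbid free vertices in $A$, which can only increase $\Psi$. Condition on the types in $A$. Every edge touching $B$ has an independent uniform sign, and the cost of a relaxed assignment does not otherwise involve the signs in $B$. So we have the profile (2.2.2), with $s=1$ and $\alpha=1-\eta$. By Lemma 2.1.1, we may match $A$ and $B$ separately, with biases $1-\eta$ and $0$.

Put $\delta=\eta\phi$, and let $M_A$ and $M_B$ be the contributions of the two sets to $M$. Then
$$(|M|-S)^+\le(|M_A|-\delta|A|)^++|M_B|+(\delta n-S)^+,$$
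and $\delta n=\phi|B|+O(1)$. We can now minimize separately over $A$ and $B$. By (4.3.1) and Lemma 4.2.1,
$$\limsup_{n\to\infty}\frac{\mathbf E\operatorname{bis}}n\le\eta f_d+(1-\eta)\,c\Bigl(\frac{\mu_1+\mu_2}2,\,1-\eta,\,\delta\Bigr).$$

By Corollary 2.3.3 and Lemma 2.3.1, replacing $\mu_2$ by $\mu_b$ can only increase the right side. By Lemma 2.2.1(a), the same is true of lowering the bias to $1/4$. The last factor then becomes $c(\nu,1/4,\delta)$, and Proposition 4.1.2 gives
$$\limsup_{n\to\infty}\frac{\mathbf E\operatorname{bis}}n\le f_d-\frac{\delta^2}8=f_d-\frac{20^{-d}}{20000}<f_d-21^{-d}.$$
The last inequality is strict. Concentration therefore yields the first assertion of the theorem, and Theorem 1.1(ii) yields the second. ∎

## Appendix

**Proof of Lemma 4.1.1.** We only need $k\ge5$. Put
$$a=1+it/2,\qquad y=t^2/4,\qquad q=1-ky/2.$$
Then $|a|^2=1+y$ and $(1+it/4)^2=a-y/4$. Twice the function in the lemma equals
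$$W=\tfrac14\operatorname{Re}(z^2a^{2k})-\operatorname{Re}\bigl[z(a-y/4)^k\bigr]+\tfrac34+V,$$
where
$$V=\tfrac14(1+4y)^k+\tfrac34-(1+y)^k=\sum_{j\ge2}\binom kj(4^{j-1}-1)y^j.$$
Completing a square, we obtain
$$W=\tfrac12\bigl(\operatorname{Re}(za^k)-q\bigr)^2+R-\operatorname{Re}(zE),\tag{A.1}$$
with
$$E=(a-y/4)^k-qa^k,\qquad R=V+\tfrac34-\tfrac14(1+y)^k-\tfrac12q^2.$$
The polynomial being squared in (A.1) has degree at most $k$ in $t$, while $R$ and $E$ have degree at most $2k$. By Lemma 2.3.2, it suffices to prove $|E|\le R$.

Since $k^2/8\le\frac12\binom k2$,
$$\begin{aligned}R&=\frac{ky}4-\frac{k^2y^2}8+\sum_{j\ge2}\binom kj\Bigl(4^{j-1}-\frac54\Bigr)y^j\\&\ge\frac{ky}4+\sum_{j\ge2}\binom kj\Bigl(4^{j-1}-\frac74\Bigr)y^j.\end{aligned}\tag{A.2}$$
On the other hand,
$$E=\frac{ky}4\,a^{k-1}(2a-1)+\sum_{j\ge2}\binom kj\Bigl(-\frac y4\Bigr)^ja^{k-j}.$$
We have $|2a-1|=(1+4y)^{1/2}\le(1+y)^2$. So, for $k\ge5$,
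$$|a^{k-1}(2a-1)|\le(1+y)^{(k+3)/2}\le(1+y)^{k-1}.$$
Using also $|a|\le1+y$, we get
$$\begin{aligned}|E|&\le\sum_{j\ge1}\binom kj\Bigl(\frac y4\Bigr)^j(1+y)^{k-j}=\Bigl(1+\frac{5y}4\Bigr)^k-(1+y)^k\\&=\frac{ky}4+\sum_{j\ge2}\binom kj\Bigl(\Bigl(\frac54\Bigr)^j-1\Bigr)y^j.\end{aligned}\tag{A.3}$$
Finally, $(5/4)^j-1\le4^{j-1}-7/4$ for every $j\ge2$. Comparing (A.2) and (A.3) term by term gives $|E|\le R$. ∎
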